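\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\el}{\mathbb L}
\newcommand{\F}{\mathcal F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\bmm}{\boldsymbol m}
\newcommand{\bj}{\boldsymbol j}
\newcommand{\bl}{\boldsymbol l}
\newcommand{\be}{\boldsymbol e}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\ind}{\mathbb I}
\newcommand{\intent}[1]{\llbracket #1\rrbracket}
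\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Davis' inequality for multi-indexed martingales]{Davis' inequality for Banach-valued multi-indexed martingales and $U$-statistics of dependent samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Burkholder--Davis--Gundy inequality, including its $\el^1$ case, for martingales with any number of indices and an arbitrary commuting filtration. For two indices, this settles the conjecture that the maximal function and the square function have comparable expectations. The upper estimate holds in smooth Banach spaces and the lower one in uniformly convex spaces. As applications, we obtain deviation, moment and decoupling inequalities for degenerate $U$-statistics of dependent samples, and an almost sure convergence theorem.
\end{abstract}

\maketitle

\section{Maximal inequalities for multi-indexed martingales}

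\subsection{Introduction and motivations}

Strong laws, convergence rates and tightness criteria for sums with several indices all require a bound on the largest partial sum. A basic example is the statistic
\begin{equation}\label{eq:Ustat}
 f_{\bmm}=\sum_{n_1=1}^{m_1}\dots\sum_{n_d=1}^{m_d}h_{\bn}\big(\xi^1_{n_1},\dots,\xi^d_{n_d}\big),
\end{equation}
built from $d$ independent samples $\xi^1,\dots,\xi^d$ and kernels with values in a Banach space. For i.i.d.\ samples, this covers the decoupled form of a $U$-statistic of order $d$, and for degenerate kernels it is a martingale in each index.

Giraudo \cite{G1} used this structure to bound the tails and moments of $U$-statistics in smooth Banach spaces. His proof applies a one-index martingale inequality repeatedly, and it relies on the independence of the data to pass from one index to the next. One would like to know what the martingale structure alone gives, and whether the resulting bound can be reversed.

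For one index the answer is classical. If $(f_n)$ is a real martingale with differences $D_n$, and $\Phi$ is a convex function of moderate growth with $\Phi(0)=0$, then
\begin{equation}\label{eq:BDG}
 K^{-1}\,\E\,\Phi\Big(\Big(\sum_nD_n^2\Big)^{1/2}\Big)\leq\E\,\Phi\Big(\max_n|f_n|\Big)\leq K\,\E\,\Phi\Big(\Big(\sum_nD_n^2\Big)^{1/2}\Big),
\end{equation}
where $K$ depends only on $\Phi$ \cite{BDG}. The endpoint $\Phi(x)=x$ is Davis' inequality \cite{D}. It is also what is needed for tails, because the best deviation bounds contained in \eqref{eq:BDG} come from functions that grow linearly at infinity.

With several indices, iteration yields \eqref{eq:BDG} for $\Phi(x)=x^q$, $q>1$ \cite{C,Met,Fa}. It fails at $q=1$. Doob's inequality is no longer available there, and once a maximum has been taken over one index, the martingale takes its values in $\ell^\infty$, where there is no square function inequality. Whether Davis' inequality holds for two indices is an old question of the theory; see \cite{B2,W}, and \cite{R}, where it is stated as a conjecture and one direction is proved. To our knowledge, the other direction was known only under restrictions on the filtration or on the martingale.

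We prove both directions, for every number of indices, for all convex functions of moderate growth, and in the largest possible classes of Banach spaces.

\subsection{A two-sided moment inequality}

Write $\intent{a,b}=\{a,\dots,b\}$ and $\N=\{0,1,\dots\}$. We order $\N^d$ coordinatewise, denote by $\be_1,\dots,\be_d$ its unit vectors, and put $\one=(1,\dots,1)$. The indicator of an event $A$ is $\ind_A$. Throughout, $(\B,\norm\cdot)$ is a real separable Banach space.

\begin{Definition}
An increasing family $(\F_{\bn})_{\bn\in\N^d}$ of $\sigma$-algebras is a commuting filtration if the operators $\E_{\bn}=\E[\,\cdot\mid\F_{\bn}]$ satisfy
\[
 \E_{\bmm}\E_{\bn}=\E_{\bmm\wedge\bn}.
\]
A family $(D_{\bn})_{\bn\geq\one}$ of integrable $\B$-valued random variables is an orthomartingale difference field if each $D_{\bn}$ is $\F_{\bn}$-measurable and $\E_{\bn-\be_k}D_{\bn}=0$ for all $k\in\intent{1,d}$.
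\end{Definition}

For $d=2$, commutation is condition (F4) of Cairoli and Walsh \cite{CW}. The partial sums $f_{\bmm}=\sum_{\one\leq\bn\leq\bmm}D_{\bn}$ satisfy $\E_{\bmm}f_{\bn}=f_{\bmm\wedge\bn}$ and vanish when a coordinate of $\bmm$ is zero. The latter is no restriction, since boundary values contribute martingales with fewer indices. For $N\geq1$ and $p\geq1$, set
\[
 M=\max_{\bn\in\intent{1,N}^d}\norm{f_{\bn}},\qquad
 S_p=\Big(\sum_{\bn\in\intent{1,N}^d}\norm{D_{\bn}}^p\Big)^{1/p}.
\]

\begin{Definition}
Let $1<r\leq2\leq s<\infty$. The space $\B$ is $r$-smooth if it has an equivalent norm whose modulus of smoothness is $O(t^r)$. It is $s$-convex if, for some equivalent norm and some $c>0$,
\begin{equation}\label{eq:convex}
 \Big\lVert\frac{x+y}2\Big\rVert^s+c\norm{x-y}^s\leq\frac{\norm x^s+\norm y^s}2,\qquad x,y\in\B.
\end{equation}
\end{Definition}

For $1<p<\infty$, the space $\el^p$ is $\min\{p,2\}$-smooth and $\max\{p,2\}$-convex. Hilbert spaces are both $2$-smooth and $2$-convex.

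For $q\geq1$, let $\Y_q$ be the class of convex functions $\Phi\colon[0,\infty)\to[0,\infty)$ such that $\Phi(0)=0$ and $x^{-q}\Phi(x)$ is non-increasing. Every convex function of moderate growth vanishing at zero belongs to some $\Y_q$.

\begin{Theorem}\label{thm:main}
Let $d,N\geq1$, let $(D_{\bn})$ be a $\B$-valued orthomartingale difference field for a commuting filtration, and let $\Phi\in\Y_q$.
\begin{enumerate}
 \item[(i)] If $\B$ is $r$-smooth, then $\E\,\Phi(M)\leq K(d,q,r,\B)\,\E\,\Phi(S_r)$.
 \item[(ii)] If $\B$ is $s$-convex, then $\E\,\Phi(S_s)\leq K(d,q,s,\B)\,\E\,\Phi(M)$.
\end{enumerate}
In particular, if $\B$ is a Hilbert space, then $\E\,\Phi(M)$ and $\E\,\Phi(S_2)$ are comparable up to constants depending only on $d$ and $q$.
\end{Theorem}

The constants depend neither on $N$ nor on the filtration, so the theorem extends to $N=\infty$ by monotone convergence. For $d=2$, $\B=\mathbb R$ and $\Phi(x)=x$, it gives the conjectured inequality
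\[
 K^{-1}\,\E\Big(\sum_{i,j}D_{i,j}^2\Big)^{1/2}\leq\E\sup_{i,j}|f_{i,j}|\leq K\,\E\Big(\sum_{i,j}D_{i,j}^2\Big)^{1/2},
\]
where $D_{i,j}=f_{i,j}-f_{i-1,j}-f_{i,j-1}+f_{i-1,j-1}$ and $K$ is universal.

Already for $d=1$, both geometric assumptions are necessary \cite{P}, and \eqref{eq:BDG} fails for $\Phi(x)=x^q$ with $q<1$.

\subsection{Deviation inequalities}

The function $\Phi_q(x)=\int_0^x\min\{u^{q-1},1\}\,du$ belongs to $\Y_q$. For a non-negative random variable $X$,
\begin{equation}\label{eq:Markov}
 \frac1q\,\PP(X>t)\leq\E\,\Phi_q(X/t)=\int_0^\infty\min\{u^{q-1},1\}\,\PP(X>tu)\,du.
\end{equation}
Theorem~\ref{thm:main} therefore controls each of the two tails by the other.

\begin{Corollary}\label{cor:dev}
Let $q\geq1$ and $t>0$. If $\B$ is $r$-smooth, then
\begin{equation}\label{eq:dev}
 \PP(M>t)\leq K(d,q,r,\B)\int_0^\infty\min\{u^{q-1},1\}\,\PP(S_r>tu)\,du.
\end{equation}
If $\B$ is $s$-convex, then
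\[
 \PP(S_s>t)\leq K(d,q,s,\B)\int_0^\infty\min\{u^{q-1},1\}\,\PP(M>tu)\,du.
\]
\end{Corollary}

The weight does not depend on $d$. In \eqref{eq:dev}, it cannot be replaced by a bounded weight that vanishes at infinity. To see this, take $d=1$, $t=1/2$, and i.i.d.\ differences equal to $1/N$ with probability $1-\rho$ and to $-(1-\rho)/(N\rho)$ otherwise. Let $\rho\to0$ and then $N\to\infty$. The left-hand side tends to $1$, while the modified right-hand side tends to $0$.

The closest earlier results are the following.
\begin{itemize}
 \item Brossard \cite{B1,B2} proved $\E M^q\asymp\E S_2^q$ for all $q>0$ when $d=2$, $\B=\mathbb R$ and the filtration is regular. This is the martingale counterpart of the Gundy--Stein theorem \cite{GS}. Regularity means that a positive martingale cannot increase by more than a fixed factor in one step. It excludes, for instance, samples with a continuous law.
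 \item Davis' inequality is known for strong martingales \cite{FI,W}. These satisfy a much stronger centering condition, which \eqref{eq:Ustat} does not satisfy in general.
 \item Rzeszut \cite{R} proved $\E M\leq K\,\E S_2$ for $d=2$ and $\B=\mathbb R$ under (F4) alone. Part (i) of Theorem~\ref{thm:main} extends his result. The main novelty of this paper is part (ii).
 \item Upper deviation bounds for orthomartingales in smooth spaces were obtained by iteration in \cite{G2}.
\end{itemize}

Our proof uses several ideas from this literature. Cutting off with a conditional probability and summing by parts goes back to \cite{GS,B1,Mer}. Testing a square function on arbitrary sets is the Carleson condition of Chang \cite{Ch} and Bernard \cite{Be}. Separating large jumps from their compensators is due to Davis \cite{D}. Adapted arrays appear in this context in \cite{L,R}.

The new step is Proposition~\ref{prop:key}, a local Carleson estimate which allows large jumps and is strong enough to be proved one index at a time. Each new index requires us to enlarge the maximal function by one compensator, at bounded cost in $\el^1$.

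\section{Applications}

\subsection{Deviation and moment inequalities for $U$-statistics of dependent samples}

Let $\xi^k=(\xi^k_i)_{i\geq1}$, $k\in\intent{1,d}$, be $d$ mutually independent sequences with values in a standard Borel space. Within each sequence, the dependence is arbitrary. The filtration $\F_{\bn}=\sigma(\xi^k_i:i\leq n_k,\ k\leq d)$ is commuting. We let the kernels depend on the whole past and put
\begin{equation}\label{eq:kernel}
 D_{\bn}=h_{\bn}\big(\xi^1_{\intent{1,n_1}},\dots,\xi^d_{\intent{1,n_d}}\big).
\end{equation}
The statistic $\sum D_{\bn}$ is called \emph{degenerate} if $(D_{\bn})$ is an orthomartingale difference field. For \eqref{eq:Ustat} with i.i.d.\ samples, this is the usual notion.

For $J\subset\intent{1,d}$ and $\bn_J\in\intent{1,N}^J$, define
\[
 V_{J,\bn_J}=\Big(\sum_{\bn_{J^c}\in\intent{1,N}^{J^c}}\E\big[\norm{D_{\bn}}^p\mid\F_{\bn-\sum_{k\notin J}\be_k}\big]\Big)^{1/p}.
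\]

\begin{Corollary}\label{cor:Ustat}
Let $\B$ be $r$-smooth, $1<p\leq r$, $q\geq1$ and $\Phi\in\Y_q$. Every degenerate statistic, and more generally every orthomartingale, satisfies
\begin{equation}\label{eq:Rosenthal}
 \E\,\Phi(M)\leq K\sum_{J\subset\intent{1,d}}\sum_{\bn_J}\E\,\Phi(V_{J,\bn_J}),
\end{equation}
where $K=K(d,p,q,r,\B)$. In particular, for $t>0$,
\begin{equation}\label{eq:Nagaev}
 \PP(M>t)\leq qK\sum_{J\subset\intent{1,d}}\sum_{\bn_J}\int_0^\infty\min\{u^{q-1},1\}\,\PP(V_{J,\bn_J}>tu)\,du.
\end{equation}
\end{Corollary}

For \eqref{eq:Ustat} with i.i.d.\ samples, the $V_{J,\bn_J}$ are the variables that appear in \cite[Theorem~1.3]{G1}. With $\Phi(x)=x^q$, inequality \eqref{eq:Rosenthal} is then the decoupled form of the moment inequality of that paper. For independent data, the integrals in \cite{G1} run over $(0,1)$ only. We have not obtained this refinement of \eqref{eq:Nagaev} for dependent samples.

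\subsection{Decoupling}

In a Hilbert space, the dependent case reduces to the independent one. Given all the samples, let the variables $\widetilde\xi^k_i$ be independent, with $\widetilde\xi^k_i$ distributed according to the conditional law of $\xi^k_i$ given $\xi^k_{\intent{1,i-1}}$. Define $\widetilde D_{\bn}$ by replacing $\xi^k_{n_k}$ with $\widetilde\xi^k_{n_k}$ in \eqref{eq:kernel}, for every $k$. Conditionally on the original samples,
\[
 \widetilde U=\sum_{\bn\in\intent{1,N}^d}\widetilde D_{\bn}
\]
is a decoupled $U$-statistic of independent data.

\begin{Corollary}\label{cor:dec}
Let $\B$ be a Hilbert space and $\Phi\in\Y_q$. For every degenerate statistic,
\[
 K^{-1}\,\E\,\Phi(\norm{\widetilde U})\leq\E\,\Phi(M)\leq K\,\E\,\Phi(\norm{\widetilde U}),
\]
where $K$ depends only on $d$ and $q$.
\end{Corollary}

For $d=1$ and $\B=\mathbb R$, this follows from Hitczenko's inequality for tangent martingales \cite{H}. The corollary allows moment bounds for independent data, such as those of \cite{GLZ}, to be applied conditionally.

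\subsection{Almost sure convergence}

Cairoli \cite{C} showed that martingales bounded in $\el\log^{d-1}\el$ converge almost surely, and that boundedness in $\el^1$ is not enough. Integrability of the maximal function is also sufficient, and it is preserved by martingale transforms.

\begin{Corollary}\label{cor:conv}
Let $(D_{\bn})$ be a Hilbert-valued orthomartingale difference field with $\E\sup_{\bn}\norm{f_{\bn}}<\infty$. Let $a_{\bn}$ be $\F_{\bn-\one}$-measurable with $|a_{\bn}|\leq1$, and put $f^a_{\bmm}=\sum_{\one\leq\bn\leq\bmm}a_{\bn}D_{\bn}$. Then
\[
 \E\sup_{\bmm}\norm{f^a_{\bmm}}\leq K(d)\,\E\sup_{\bmm}\norm{f_{\bmm}},
\]
and $f^a_{\bmm}$ converges almost surely as $\min_km_k\to\infty$. In particular, so does $f_{\bmm}$.
\end{Corollary}

\section{Proofs}

We fix $N$, restrict the indices to $\intent{0,N}^d$, and take $\F_{N\one}$ as the underlying $\sigma$-algebra. Let $\E^k_i$ be the conditional expectation $\E_{\bn}$ with $n_k=i$ and all other coordinates equal to $N$. Thus $\E_{\bn}=\E^1_{n_1}\cdots\E^d_{n_d}$. For a real integrable $g$, put
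\[
 g^*=\max_{\bn}|\E_{\bn}g|,\qquad
 Y^k_i(g)=\max_{\bn:\,n_k=i}|\E_{\bn}g-\E_{\bn-\be_k}g|^2\quad(1\leq i\leq N).
\]
The norm of $\el^q$ is written $\norm\cdot_q$. The letter $K$ denotes constants which may change from line to line and depend only on $d$, the exponents and $\B$.

Set $\phi_Q(x)=\min\{x^Q,x\}$. By Lemma~\ref{lem:Phi} and homogeneity, it suffices to prove Theorem~\ref{thm:main} with $\Phi$ replaced by $\phi_Q$, for all sufficiently large $Q$. We will use
\begin{equation}\label{eq:split}
 \phi_Q(a+b)\leq(2a)^Q+2b,\qquad a,b\geq0.
\end{equation}

\subsection{A pointwise inequality in uniformly convex spaces}

In Subsections 3.1 to 3.3, the norm of $\B$ satisfies \eqref{eq:convex}. Then $\B$ is reflexive and its dual is separable. By measurable selection, there is a Borel map $x\mapsto x^\sharp$ into the dual such that
\[
 \norm{x^\sharp}=s\norm x^{s-1},\qquad\langle x^\sharp,x\rangle=s\norm x^s.
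\]
The functional $x^\sharp$ is a subgradient of $\norm\cdot^s$ at $x$.

\begin{Lemma}\label{lem:point}
Let $x,y\in\B$ and $a,b\geq0$, and put $L=a^2\langle x^\sharp,y-x\rangle+2a(b-a)\norm x^s$. Then
\[
 c\,b^2\norm{y-x}^s\leq b^2\norm y^s-a^2\norm x^s-L+9s(b-a)^2\norm x^s+s\,\ind_{\{2b<a\}}\,a^2\norm x^{s-1}\norm y.
\]
\end{Lemma}

\begin{proof}
Let $R=\norm y^s-\norm x^s-\langle x^\sharp,y-x\rangle$. Inequality \eqref{eq:convex} and the subgradient inequality at the midpoint give $R\geq2c\norm{y-x}^s$. We also have
\begin{equation}\label{eq:radial}
 \langle x^\sharp,y-x\rangle^2\leq2s\norm x^sR.
\end{equation}
This is clear for $x=0$. Otherwise, let $\tau=\langle x^\sharp,y\rangle/(s\norm x^s)$. Then $\langle x^\sharp,y-x\rangle=s\norm x^s(\tau-1)$ and $\norm y\geq|\tau|\norm x$. Since $|\tau|^s\geq1+\frac s2(\tau^2-1)$ for $s\geq2$, we get $R\geq\frac s2(\tau-1)^2\norm x^s$, which is \eqref{eq:radial}.

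Now use the identity
\[
 b^2\norm y^s-a^2\norm x^s-L=b^2R+(b^2-a^2)\langle x^\sharp,y-x\rangle+(b-a)^2\norm x^s.
\]
If $2b\geq a$, then $|b^2-a^2|\leq3b|b-a|$. By \eqref{eq:radial}, the middle term is then at least $-\frac12b^2R-9s(b-a)^2\norm x^s$. If $2b<a$, the middle term equals $(a^2-b^2)(s\norm x^s-\langle x^\sharp,y\rangle)$, which is at least $-sa^2\norm x^{s-1}\norm y$. The lemma follows in both cases.
\end{proof}

\subsection{Key ingredient: a local Carleson estimate}

\subsubsection{Statement}
Define the sublinear operators
\[
 \mathcal T_kg=g^*+\Big(\sum_{i=1}^N\E^k_{i-1}Y^k_i(g)\Big)^{1/2},\qquad k\in\intent{1,d}.
\]
By Lemma~\ref{lem:classical}, they are bounded on $\el^q$ for $2\leq q<\infty$. Put
\[
 g^{(0)}=M^{1/2},\qquad g^{(k)}=\mathcal T_kg^{(k-1)}.
\]
These variables belong to $\el^2$ and increase with $k$. Let $\delta_kf$ be the mixed difference of $f$ in the first $k$ indices:
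\[
 \delta_0f_{\bn}=f_{\bn},\qquad\delta_kf_{\bn}=\delta_{k-1}f_{\bn}-\delta_{k-1}f_{\bn-\be_k}.
\]
In particular, $\delta_df_{\bn}=D_{\bn}$.

\begin{Proposition}\label{prop:key}
Let $k\in\intent{0,d}$, $\bl\in\intent{0,N}^{d-k}$ and $\lambda>0$. For $\bmm\in\intent{1,N}^k$, let $U_{\bmm}\geq0$ be $\F_{(\bmm,\bl)}$-measurable, with
\[
 U_{\bmm}=0\quad\text{on}\quad\big\{\E_{(\bmm,\bl)}g^{(k)}>\lambda^{1/2}\big\}.
\]
Then
\begin{equation}\label{eq:key}
 \E\sum_{\bmm}\norm{\delta_kf_{(\bmm,\bl)}}^sU_{\bmm}\leq K\lambda^s\,\E\max_{\bmm}U_{\bmm}.
\end{equation}
\end{Proposition}

We argue by induction on $k$. When $k=0$, the index $\bmm$ is empty and the sum has one term.

\subsubsection{The case $k=0$}
The variable $\norm{f_{\bl}}^{1/2}$ is $\F_{\bl}$-measurable and at most $g^{(0)}$. Hence it is at most $\E_{\bl}g^{(0)}$. Thus $\norm{f_{\bl}}\leq\lambda$ wherever the weight is non-zero, and \eqref{eq:key} follows.

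\subsubsection{Induction step: from $k-1$ to $k$}
By homogeneity, we may take $\lambda=1$. Writing $U_{\bmm}=\int_0^\infty\ind_{\{U_{\bmm}>t\}}\,dt$, we may also assume that $U_{\bmm}=\ind_{B_{\bmm}}$ for some events $B_{\bmm}$. Set
\[
 A=\Big(\bigcup_{\bmm}B_{\bmm}\Big)\cap\{g^{(k)}\leq2\},\qquad g=g^{(k-1)}.
\]
We drop the fixed index $\bl$ and write $\bmm=(\bj,i)$ with $\bj\in\intent{1,N}^{k-1}$, now allowing $i=0$. Put
\[
 F_{\bj,i}=\delta_{k-1}f_{(\bj,i,\bl)},\qquad g_{\bj,i}=\E_{\bj,i}\,g,\qquad\pi_{\bj,i}=\E_{\bj,i}\ind_A.
\]
For fixed $\bj$, these are martingales in $i$ for the filtration $(\F_{\bj,i})_i$; for $F$ this uses commutation. Also $F_{\bj,0}=0$. By the conditional Markov inequality, $\pi_{\bj,i}\geq1/2$ on $B_{\bj,i}$. It is therefore enough to show that
\begin{equation}\label{eq:goal}
 \Sigma:=\E\sum_{\bj}\sum_{i=1}^N\pi_{\bj,i}^2\norm{F_{\bj,i}-F_{\bj,i-1}}^s\leq K\,\PP(A).
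\end{equation}

\emph{Step 1: consequences of the definition of $A$.} On $A$, we have
\begin{equation}\label{eq:onA}
 M\leq4,\qquad g^*\leq2,\qquad\sum_{i=1}^N\E^k_{i-1}Y^k_i(g)\leq4.
\end{equation}
An $\F_{\bj,i}$-measurable event that is disjoint from $A$ is almost surely contained in $\{\pi_{\bj,i}=0\}$. Consequently,
\begin{equation}\label{eq:support}
 g_{\bj,i}\leq2\quad\text{and}\quad\norm{F_{\bj,i}}\leq2^{k+1}\qquad\text{on }\{\pi_{\bj,i}>0\}.
\end{equation}
Moreover, $\pi_{\bj,i}=0$ almost surely on $\{\pi_{\bj,i-1}=0\}$.

Fix $i\geq1$, and let $W_{\bj}\geq0$ be bounded and $\F_{\bj,i}$-measurable. The induction hypothesis gives two estimates:
\begin{align}
 \E\sum_{\bj}\norm{F_{\bj,i}}^sW_{\bj}&\leq K\mu^s\,\E\max_{\bj}W_{\bj}&&\text{if }W_{\bj}=0\text{ on }\{g_{\bj,i}^2>\mu\},\label{eq:upper}\\
 \E\sum_{\bj}\norm{F_{\bj,i-1}}^sW_{\bj}&\leq K\,\E\max_{\bj}W_{\bj}&&\text{if }W_{\bj}=0\text{ on }\{\pi_{\bj,i-1}=0\}.\label{eq:lower}
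\end{align}
The first is the hypothesis itself, with fixed indices $(i,\bl)$. For the second, replace $W_{\bj}$ by $\E_{\bj,i-1}W_{\bj}=\E^k_{i-1}W_{\bj}$, which does not change the left-hand side. By \eqref{eq:support}, the new weights vanish on $\{g_{\bj,i-1}>2\}$. Their maximum is at most $\E^k_{i-1}\max_{\bj}W_{\bj}$. The hypothesis with fixed indices $(i-1,\bl)$ and $\lambda=4$ now gives \eqref{eq:lower}.

\emph{Step 2: summation by parts.} Apply Lemma~\ref{lem:point} with
\[
 x=F_{\bj,i-1},\qquad y=F_{\bj,i},\qquad a=\pi_{\bj,i-1},\qquad b=\pi_{\bj,i}.
\]
By \eqref{eq:support}, all the terms are integrable, and $L$ has mean zero. The terms $b^2\norm y^s-a^2\norm x^s$ telescope in $i$.

We split the last term of the lemma according to the size of $g_{\bj,i}$. On $\{2b<a\}$ we have $a^2\leq4(b-a)^2$, and in all cases $\norm x^{s-1}\norm y\leq\norm x^s+\norm y^s$. We use these two bounds when $g_{\bj,i}\leq4$. This gives $\Sigma\leq K(P_1+P_2+P_3)$, where
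\begin{align*}
 P_1&=\E\sum_{\bj}\pi_{\bj,N}^2\norm{F_{\bj,N}}^s,\\
 P_2&=\E\sum_{\bj,i}(\pi_{\bj,i}-\pi_{\bj,i-1})^2\Big(\norm{F_{\bj,i-1}}^s+\norm{F_{\bj,i}}^s\,\ind_{\{g_{\bj,i}\leq4\}}\Big),\\
 P_3&=\E\sum_{\bj,i}\pi_{\bj,i-1}^2\norm{F_{\bj,i-1}}^{s-1}\norm{F_{\bj,i}}\,\ind_{\{g_{\bj,i}>4\}}.
\end{align*}
By \eqref{eq:support}, \eqref{eq:upper} with $\mu=4$, and Lemma~\ref{lem:classical}(a),
\[
 P_1\leq K\norm{(\ind_A)^*}_2^2\leq K\,\PP(A).
\]
For $P_2$, apply \eqref{eq:lower}, and \eqref{eq:upper} with $\mu=16$, for each $i$. Lemma~\ref{lem:classical}(b) then yields
\[
 P_2\leq K\,\E\sum_{i=1}^NY^k_i(\ind_A)\leq K\,\PP(A).
\]

\emph{Step 3: large jumps.} For integers $v\geq2$, define
\[
 \Lambda^v_{\bj,i}=\{\pi_{\bj,i-1}>0,\ 2^v<g_{\bj,i}\leq2^{v+1}\},\qquad
 W^v_{\bj,i}=\pi_{\bj,i-1}^2\,\ind_{\Lambda^v_{\bj,i}}.
\]
Young's inequality gives
\[
 \norm x^{s-1}\norm y\leq4^v\norm x^s+4^{v(1-s)}\norm y^s.
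\]
We bound the contribution of the first term by \eqref{eq:lower}, and that of the second by \eqref{eq:upper} with $\mu=4^{v+1}$. Both have the same order in $v$, and we obtain
\begin{equation}\label{eq:P3}
 P_3\leq K\sum_{i=1}^N\sum_{v\geq2}4^v\,\E\max_{\bj}W^v_{\bj,i}.
\end{equation}

Let $\boldsymbol N=(N,\dots,N)\in\N^{k-1}$, and put
\[
 \bar\pi_{i-1}=\pi_{\boldsymbol N,i-1},\qquad Z_i=\max_{\bj}|g_{\bj,i}-g_{\bj,i-1}|^2\leq Y^k_i(g).
\]
On $\Lambda^v_{\bj,i}$ we have $g_{\bj,i-1}\leq2$ by \eqref{eq:support}, and hence $Z_i\geq4^{v-1}$. This event is $\F_{\bj,i}$-measurable, and $\pi_{\bj,i-1}=\E_{\bj,i}\bar\pi_{i-1}$ by commutation. Therefore
\[
 \pi_{\bj,i-1}\ind_{\Lambda^v_{\bj,i}}=\E_{\bj,i}\big[\bar\pi_{i-1}\ind_{\Lambda^v_{\bj,i}}\big]\leq\big(\bar\pi_{i-1}\ind_{\{Z_i\geq4^{v-1}\}}\big)^*.
\]
By Lemma~\ref{lem:classical}(a) in $\el^2$ and the bound $\bar\pi_{i-1}\leq1$,
\[
 \E\max_{\bj}W^v_{\bj,i}\leq K\,\E\big[\bar\pi_{i-1}\ind_{\{Z_i\geq4^{v-1}\}}\big].
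\]
Insert this in \eqref{eq:P3} and sum over $v$. Since $Z_i$ is $\F_{\boldsymbol N,i}$-measurable, we have $\E_{\boldsymbol N,i-1}Z_i=\E^k_{i-1}Z_i$. Hence
\[
 P_3\leq K\sum_{i=1}^N\E[\bar\pi_{i-1}Z_i]=K\,\E\Big[\ind_A\sum_{i=1}^N\E^k_{i-1}Z_i\Big]\leq4K\,\PP(A),
\]
by the last inequality in \eqref{eq:onA}. This proves \eqref{eq:goal} and Proposition~\ref{prop:key}.\qed

\subsection{Proof of Theorem~\ref{thm:main}(ii)}

Let $Q>s$, and put $w_{\bn}=(\E_{\bn}g^{(d)})^2$ and $w=\max_{\bn}w_{\bn}$. We first show that
\begin{equation}\label{eq:w}
 \E\,\phi_Q(w)\leq K\,\E\,\phi_Q(M).
\end{equation}
Let $\mathcal T$ be one of the $\mathcal T_k$ or the map $g\mapsto g^*$, and let $g\geq0$. Write $g=g\ind_{\{g\leq1\}}+g\ind_{\{g>1\}}$. Sublinearity, \eqref{eq:split}, and boundedness on $\el^{2Q}$ and $\el^2$ give
\[
 \E\,\phi_Q\big((\mathcal Tg)^2\big)\leq K\,\E\big[g^{2Q}\ind_{\{g\leq1\}}+g^2\ind_{\{g>1\}}\big]=K\,\E\,\phi_Q(g^2).
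\]
Applying this $d+1$ times proves \eqref{eq:w}.

As in the case $k=0$ above, $\norm{D_{\bn}}\leq2^dw_{\bn}$. Thus $S_s^s=\sum_{v\in\mathbb Z}\sigma_v^s$, where
\[
 \sigma_v^s=\sum_{\bn}\norm{D_{\bn}}^s\,\ind_{\{2^v<w_{\bn}\leq2^{v+1}\}}.
\]
For a bounded $u\geq0$, apply Proposition~\ref{prop:key} with $k=d$, $\lambda=2^{v+1}$ and $U_{\bn}=(\E_{\bn}u)\ind_{\{2^v<w_{\bn}\leq2^{v+1}\}}$. We get
\begin{equation}\label{eq:level}
 \E[u\sigma_v^s]\leq K2^{vs}\,\E\big[u^*\ind_{\{w>2^v\}}\big].
\end{equation}

The variable $\sigma_v$ vanishes outside $\{w>2^v\}$. Taking $u=1$ and using H\"older's inequality, we find $\E\sigma_v\leq K2^v\,\PP(w>2^v)$. Hence
\begin{equation}\label{eq:high}
 \E\sum_{v\geq0}\sigma_v\leq K\,\E\big[w\ind_{\{w>1\}}\big].
\end{equation}
For the remaining levels, put $\sigma_-^s=\sum_{v<0}\sigma_v^s$. Summing \eqref{eq:level} gives
\[
 \E[u\sigma_-^s]\leq K\,\E\big[u^*\min\{w,1\}^s\big].
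\]
By duality in $\el^{Q/s}$ and Lemma~\ref{lem:classical}(a),
\begin{equation}\label{eq:low}
 \E\sigma_-^Q\leq K\,\E\min\{w,1\}^Q.
\end{equation}
Finally, $S_s\leq\sigma_-+\sum_{v\geq0}\sigma_v$. By \eqref{eq:split}, \eqref{eq:high} and \eqref{eq:low}, we have $\E\,\phi_Q(S_s)\leq K\,\E\,\phi_Q(w)$. Together with \eqref{eq:w}, this completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:main}(i)}

Let $\B$ be $r$-smooth, and put $r'=r/(r-1)$. We work with \emph{adapted arrays} $x=(x_{\bn})_{\bn\in\intent{1,N}^d}$, meaning that $x_{\bn}$ is integrable, $\B$-valued and $\F_{\bn}$-measurable. Define
\[
 \Delta_{\bn}=\prod_{k=1}^d(\E^k_{n_k}-\E^k_{n_k-1}),\quad
 Tx=\max_{\bmm}\Big\lVert\sum_{\one\leq\bn\leq\bmm}\Delta_{\bn}x_{\bn}\Big\rVert,\quad
 \sigma(x)=\Big(\sum_{\bn}\norm{x_{\bn}}^r\Big)^{1/r}.
\]
For $x=D$, we have $Tx=M$ and $\sigma(x)=S_r$.

\begin{Proposition}\label{prop:adapted}
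For $1\leq q<\infty$ and every adapted array $x$, we have $\norm{Tx}_q\leq K\norm{\sigma(x)}_q$.
\end{Proposition}

\begin{proof}
The variables $\Delta_{\bn}x_{\bn}$ form an orthomartingale difference field, and $\norm{\Delta_{\bn}x_{\bn}}\leq2^d\norm{x_{\bn}}^*$. For $q>1$, the claim follows from parts (c) and (a) of Lemma~\ref{lem:classical}.

For $q=1$, we use induction on $d$, the case $d=0$ being trivial. Put $g=\sigma(x)^{1/2}$ and $g_{\bn}=\E_{\bn}g$. Since $\norm{x_{\bn}}\leq g_{\bn}^2$, we may define $b_{\bn}=\norm{x_{\bn}}^rg_{\bn}^{2-2r}$, with $b_{\bn}=0$ when $x_{\bn}=0$. Jensen's inequality for the negative power gives
\begin{equation}\label{eq:energy}
 \E\sum_{\bn}b_{\bn}\leq\E\sum_{\bn}\norm{x_{\bn}}^rg^{2-2r}=\E\sigma(x).
\end{equation}

Suppose that $g_{\bn}>2g_{\bn-\one}$. Move from $\bn$ to $\bn-\one$ by decreasing the coordinates $1,\dots,d$ in turn. At some step, $g$ decreases by more than $g_{\bn}/(2d)$. Let $k(\bn)$ be the first such step, and put $k(\bn)=0$ if $g_{\bn}\leq2g_{\bn-\one}$. The arrays $x^k_{\bn}=x_{\bn}\ind_{\{k(\bn)=k\}}$, $0\leq k\leq d$, are adapted and add up to $x$.

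Let $k\geq1$. On $\{k(\bn)=k\}$ we have $g_{\bn}^2\leq4d^2Y^k_{n_k}(g)$. Let $T_i$ be the analogue of $Tx^k$ for the slice $(x^k_{\bn})_{n_k=i}$, which has $d-1$ indices. Then $Tx^k\leq\sum_i(T_i+\E^k_{i-1}T_i)$. The induction hypothesis and H\"older's inequality give
\begin{align*}
 \E\,Tx^k&\leq K\,\E\sum_i\Big(\sum_{\bn:\,n_k=i}\norm{x^k_{\bn}}^r\Big)^{1/r}
 \leq K\,\E\sum_iY^k_i(g)^{1/r'}\Big(\sum_{\bn:\,n_k=i}b_{\bn}\Big)^{1/r}\\
 &\leq K\Big(\E\sum_iY^k_i(g)\Big)^{1/r'}\Big(\E\sum_{\bn}b_{\bn}\Big)^{1/r}\leq K\,\E\sigma(x).
\end{align*}
The last step uses \eqref{eq:energy} and Lemma~\ref{lem:classical}(b).

It remains to treat $x^0$. For $v\in\mathbb Z$, put
\[
 G^v_{\bn}=\{2^v<g_{\bn-\one}^2\leq2^{v+1}\},\qquad y^v_{\bn}=x^0_{\bn}\ind_{G^v_{\bn}},\qquad\beta_v=\E\sum_{\bn}b_{\bn}\ind_{G^v_{\bn}}.
\]
Then $x^0=\sum_vy^v$. Since $G^v_{\bn}\in\F_{\bn-\one}$, the variable $Ty^v$ vanishes outside $\{(g^*)^2>2^v\}$. Moreover, $g_{\bn}^2\leq2^{v+3}$ wherever $y^v_{\bn}\neq0$, so $\E\sigma(y^v)^r\leq K2^{v(r-1)}\beta_v$. By H\"older's inequality and the case $q=r$,
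\[
 \E\,Ty^v\leq K\Big(2^v\,\PP\big((g^*)^2>2^v\big)\Big)^{1/r'}\beta_v^{1/r}.
\]
Summing over $v$, and using \eqref{eq:energy} and Lemma~\ref{lem:classical}(a), we obtain
\[
 \E\,Tx^0\leq K\norm{g^*}_2^{2/r'}\Big(\sum_v\beta_v\Big)^{1/r}\leq K\,\E\sigma(x).\qedhere
\]
\end{proof}

We can now prove part (i). Let $Q>1$ and $H=\{S_r>1\}$. Write $D=x'+x''$, where
\[
 x'_{\bn}=D_{\bn}\ind_{\{\E_{\bn}\ind_H\leq1/2\}}.
\]
Since $\norm{x'_{\bn}}\leq2\E_{\bn}[\norm{D_{\bn}}\ind_{H^c}]$, Lemma~\ref{lem:classical}(a) gives
\[
 \E\sigma(x')^Q\leq K\,\E[S_r^Q\ind_{H^c}].
\]
The array $x''$ vanishes outside $\widetilde H=\{(\ind_H)^*>1/2\}$, and $\PP(\widetilde H)\leq K\,\PP(H)$ by the same lemma. Hence
\[
 \E\sigma(x'')\leq\E[S_r\ind_H]+\PP(\widetilde H)\leq K\,\E[S_r\ind_H].
\]
Since $M\leq Tx'+Tx''$, inequality \eqref{eq:split} and Proposition~\ref{prop:adapted} with $q=Q$ and $q=1$ give $\E\,\phi_Q(M)\leq K\,\E\,\phi_Q(S_r)$.\qed

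\subsection{Proofs of the results of Section 2}

\begin{proof}[Proof of Corollary~\ref{cor:Ustat}]
Let $\Psi$ be continuous and non-decreasing, with $\Psi(0)=0$ and $\Psi(2x)\leq\beta\Psi(x)$. By \cite[Theorem~21.1]{Bu}, every real martingale difference sequence $(\eta_i,\mathcal G_i)$ satisfies
\[
 \E\,\Psi\Big(\Big|\sum_i\eta_i\Big|\Big)\leq K_\beta\,\E\,\Psi\Big(\Big(\sum_i\E[\eta_i^2\mid\mathcal G_{i-1}]\Big)^{1/2}\Big)+K_\beta\,\E\,\Psi\Big(\max_i|\eta_i|\Big).
\]
Take $\Psi(x)=\Phi(x^{2/p})$ and $\eta_i=\varepsilon_ia_i^{1/2}$, where $(a_i)$ is non-negative and adapted and the $\varepsilon_i$ are independent random signs. The Paley--Zygmund inequality in the signs shows that
\[
 \E\,\Phi\Big(\Big(\sum_ia_i\Big)^{1/p}\Big)\leq K\,\E\,\Phi\Big(\Big(\sum_i\E[a_i\mid\mathcal G_{i-1}]\Big)^{1/p}\Big)+K\sum_i\E\,\Phi\big(a_i^{1/p}\big).
\]
Truncation removes any integrability assumption on the $a_i$.

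Apply this to $S_p^p=\sum_{\bn}\norm{D_{\bn}}^p$ in each of the $d$ indices in turn. By commutation, the summands remain adapted. At each step, the index is either summed with a conditional expectation or taken outside the expectation. Hence $\E\,\Phi(S_p)$ is bounded by the right-hand side of \eqref{eq:Rosenthal}. Since $S_r\leq S_p$, Theorem~\ref{thm:main}(i) gives \eqref{eq:Rosenthal}. Then \eqref{eq:Markov} gives \eqref{eq:Nagaev}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dec}]
Let $\widetilde M$ and $\widetilde S_2$ be the maximal and square functions of $\widetilde D$. For each $\bn$, the arguments of $h_{\bn}$ have the same joint law in $D_{\bn}$ and in $\widetilde D_{\bn}$. It follows that $\widetilde D$ is degenerate conditionally on the original samples. Theorem~\ref{thm:main} gives
\[
 \E\,\Phi(M)\asymp\E\,\Phi(S_2),\qquad\E\,\Phi(\widetilde M)\asymp\E\,\Phi(\widetilde S_2).
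\]

To compare the square functions, we make the replacement in one sample at a time. Condition on all the variables attached to the other samples. The sums $\sum_{\bn:\,n_k=i}\norm{h_{\bn}}^2$, $i\leq N$, before and after the replacement in sample $k$, form two non-negative tangent sequences. That is, their terms have the same conditional laws given the past. By \cite{H}, the sums of two such sequences have comparable $\Psi$-moments for every $\Psi$ as in the previous proof. With $\Psi(x)=\Phi(x^{1/2})$, this yields $\E\,\Phi(S_2)\asymp\E\,\Phi(\widetilde S_2)$.

Finally, let $R_1,\dots,R_N$ be the partial sums of independent centered vectors in a normed space. Symmetrization and L\'evy's inequality give $\E\,\Phi(\max_i\norm{R_i})\leq2\,\E\,\Phi(2\norm{R_N})$. Apply this conditionally in each index, with the maximum over the indices not yet treated included in the norm. We get $\E\,\Phi(\widetilde M)\leq K\,\E\,\Phi(\norm{\widetilde U})$. The reverse bound is trivial.
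\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conv}]
The field $(a_{\bn}D_{\bn})$ is an orthomartingale difference field whose square function is at most that of $D$. The two parts of Theorem~\ref{thm:main} therefore give the stated inequality. They also show that $\E(\sum_{\bn}\norm{D_{\bn}}^2)^{1/2}<\infty$. Applying part (i) to the differences outside $\intent{1,L}^d$, we get
\[
 \E\sup_{\bmm,\bmm'\geq L\one}\norm{f^a_{\bmm}-f^a_{\bmm'}}\leq K\,\E\Big(\sum_{\bn\notin\intent{1,L}^d}\norm{D_{\bn}}^2\Big)^{1/2}.
\]
The right-hand side tends to zero as $L\to\infty$. The supremum is non-increasing in $L$, so it tends to zero almost surely.
\end{proof}

\appendix
\section{Classical inequalities and convex functions}

We keep the notation of Section 3.

\begin{Lemma}\label{lem:classical}
Let $1<q,r<\infty$.
\begin{enumerate}
 \item[(a)] We have $\norm{g^*}_q\leq K\norm g_q$ and, for every finite family $(g_\nu)$,
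 \[
  \Big\lVert\Big(\sum_\nu(g_\nu^*)^r\Big)^{1/r}\Big\rVert_q\leq K\Big\lVert\Big(\sum_\nu|g_\nu|^r\Big)^{1/r}\Big\rVert_q.
 \]
 \item[(b)] If $q\geq2$, then
 \[
  \Big\lVert\sum_iY^k_i(g)\Big\rVert_{q/2}+\Big\lVert\sum_i\E^k_{i-1}Y^k_i(g)\Big\rVert_{q/2}\leq K\norm g_q^2.
 \]
 \item[(c)] If $\B$ is $r$-smooth, then every orthomartingale difference field satisfies $\norm M_q\leq K\norm{S_r}_q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) For $d=1$, these are Doob's inequality and its Fefferman--Stein extension \cite[Chapter~3]{HNVW}. In general, $g^*$ is bounded by the composition of the $d$ one-index maximal operators.

(b) We have $Y^k_i(g)^{1/2}\leq\big((\E^k_i-\E^k_{i-1})g\big)^*$. The first term is therefore bounded by (a) with $r=2$ and Burkholder's square function inequality. For the second, use $\norm{\sum_i\E^k_{i-1}a_i}_p\leq p\norm{\sum_ia_i}_p$, which holds for $a_i\geq0$ and $p\geq1$ \cite{Bu}.

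(c) By (a), it suffices to bound the final sum. For $d=1$, this is Pisier's inequality \cite{P}; see also \cite[Section~3.5]{HNVW}. Its constant depends only on $q$, $r$ and the constant in the case $q=r$. By Fubini's theorem, the latter is the same for $\B$ and for $\ell^r(\B)$. As in \cite{G1,G2}, we apply the inequality in one index at a time, regarding the indices already treated as coordinates in $\ell^r(\B)$.
\end{proof}

\begin{Lemma}\label{lem:Phi}
Let $\Phi\in\Y_q$ and $Q\geq q+1$. If non-negative random variables $X,Z$ satisfy $\E\,\phi_Q(X/t)\leq C\,\E\,\phi_Q(Z/t)$ for all $t>0$, then $\E\,\Phi(X)\leq K(q)\,C\,\E\,\Phi(Z)$.
\end{Lemma}

\begin{proof}
Let $\Phi'$ be the right derivative of $\Phi$, and let $\nu$ be the measure on $[0,\infty)$ with $\nu([0,t])=\Phi'(t)$. Then $\Phi(x)=\int(x-t)_+\,\nu(dt)$. Put
\[
 \Theta(x)=\int t\,\phi_Q(x/t)\,\nu(dt),
\]
where the integrand at $t=0$ is its increasing limit $x$. Clearly $\Phi\leq\Theta$, and the assumption gives $\E\,\Theta(X)\leq C\,\E\,\Theta(Z)$.

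Since $x\Phi'(x)\leq q\Phi(x)$, we have $x\Phi'(2^vx)\leq q2^{v(q-1)}\Phi(x)$ for $v\geq0$. Splitting the integral dyadically gives
\[
 \Theta(x)\leq x\Phi'(x)+\sum_{v\geq0}2^{-v(Q-1)}x\,\Phi'(2^{v+1}x)\leq K(q)\,\Phi(x).\qedhere
\]
\end{proof}

\end{document}
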